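# Prime elements on almost every line of a number field

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $K$ be any number field, of degree $n$, and let $s$ be a non-zero integer of $K$. We prove that almost every line $\alpha+\mathbb Zs$ contains the number of prime elements predicted by the Bateman–Horn conjecture. In a box with $X$ points, such a line has only about $X^{1/n}$ points. This extends the Fouvry–Iwaniec theorem from $x^2+y^2$ to norm forms of every degree. We also obtain the Hardy–Littlewood and Goldbach asymptotics for almost all shifts on any prescribed line, and the Bateman–Horn asymptotic for all triangular systems of norm forms. The results are unconditional. They rest on a bilinear estimate that holds even when both factors have norm much larger than the length of the line.

## 1. Introduction

Kai, Mimura, Munemasa, Seki and Yoshino extended the Green–Tao theorem to all number fields.

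**Theorem 1.1** ([KMMSY]). *Let $K$ be a number field and $S\subseteq\mathcal O_K$ a finite set. There are $\alpha\in\mathcal O_K$ and a positive rational integer $k$ such that $\alpha+kS$ consists of prime elements.*

It is natural to ask for an asymptotic count of these *constellations*. Kai [Kai23] proved one when $k$ ranges over all of $\mathcal O_K$. He notes that for $k\in\mathbb Z$ the frequency is known only up to a bounded factor.

The difficulty is already present for $S=\{0,s\}$. Here one must decide whether the prime elements are distributed as expected among the *lines* $\alpha+\mathbb Zs$. For the Gaussian integers this is a theorem of Fouvry and Iwaniec.

**Theorem 1.2** ([FI97]). *Let $\chi$ be the non-trivial character modulo $4$, and put $\mathfrak S(a)=\prod_{p\nmid a}\bigl(1-\frac{\chi(p)}{p-1}\bigr)$. For every $A>0$ and all complex numbers $|\lambda_a|\le1$,*
$$\sum_{a^2+b^2\le X}\lambda_a\Lambda(a^2+b^2)=\sum_{a^2+b^2\le X}\lambda_a\mathfrak S(a)+O_A\bigl(X(\log X)^{-A}\bigr),$$
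*where $a,b$ run over positive integers.*

Lam, Schindler and Xiao [LSX20] extended this to definite binary quadratic forms. Green–Sawhney [GS24] and Achenjang–Woo [AW26] impose several linear conditions at once, again for quadratic forms. We know of no analogue of Theorem 1.2 in degree greater than two. We prove one in every degree. In its simplest form, our result is as follows.

**Theorem 1.3** (Primes on almost every line). *Let $K$ be a number field of degree $n\ge2$ with integral basis $\omega_1,\dots,\omega_n$, and let $F(x)=N_{K/\mathbb Q}(x_1\omega_1+\dots+x_n\omega_n)$. Let $A>0$. For all but $O(N^{n-1}(\log N)^{-A})$ integer vectors $a\in[-N,N]^{n-1}$,*
$$\sum_{1\le k\le N}\Lambda(|F(a,k)|)=\mathfrak S(a)N+O\bigl(N(\log N)^{-A}\bigr),$$
*where $\mathfrak S(a)$ is the Bateman–Horn constant of the polynomial $F(a,t)$.*

The Bateman–Horn conjecture is known on average over all polynomials of a given degree [SS23, BST22]. The polynomials in Theorem 1.3 form a thin family, since they all have a root in the same field. Maynard [May20] counts prime values of incomplete norm forms on one fixed subspace, and his asymptotic requires at least three quarters of the variables to be free. Theorem 1.3 averages over the fixed coordinates, but leaves only one variable free.

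The same method gives the following results, which are stated precisely in Section 2.

**Theorem 1.4.** *Let $K$ be any number field.*

1. *For all $h,s\in\mathcal O_K$ with $s\ne0$, the pairs $(\alpha,k)\in\mathcal O_K\times\mathbb Z$ for which $\alpha$ and $\alpha+h+ks$ are prime obey the Hardy–Littlewood asymptotic.*
2. *On every line in $\mathcal O_K$, the prime pair and binary Goldbach asymptotics hold at almost every point.*

**Theorem 1.5.** *For $1\le j\le d$, let $F_j$ be the norm form of a number field of degree $j$, with respect to an integral basis beginning with $1$. Then*
$$|F_1(x_1)|,\quad |F_2(x_1,x_2)|,\quad\dots,\quad |F_d(x_1,\dots,x_d)|$$
*are simultaneously prime infinitely often, with the Bateman–Horn frequency.*

An example is the triple $x$, $x^2+y^2$, $x^3+2y^3+4z^3-6xyz$. In Theorem 1.4 (2), primes of norm $X$ are averaged over only $X^{1/n}$ shifts. For comparison, the asymptotic of Matomäki, Radziwiłł and Tao [MRT19] for rational primes uses $X^{8/33+\varepsilon}$ consecutive shifts.

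Theorem 1.4 (1) settles the counting problem for two-point constellations. **We do not obtain an asymptotic for the dilates of a fixed shape with three or more points.** For longer patterns our results apply when the points move independently, or when the system is triangular.

We now describe the main obstacle. Sieve identities lead to sums $\sum\alpha(m)\beta(l)g(ml)$, where $g$ is an arbitrary function that is constant on lines. The usual application of the Cauchy–Schwarz inequality needs many multiples of the smaller factor on a line. It therefore handles factors of norm up to $X^{1/n}$, whereas factors of norm up to $X^{1/2}$ occur.

We start by reading $ml-m'l'$ as the determinant of the vectors $(m,l')$ and $(m',l)$. This idea is not new: we took it from the treatment of shifted primes in [Ope26]. The new steps are the following.

- **Changing the direction.** We use shifts $jk$, with $j$ a small prime, and apply the Cauchy–Schwarz inequality to the vectors. A bias in one direction then produces a bias in many directions $D$, at the cost of a twist by characters modulo $D$.
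- **Removing the twist.** The average over $k$ makes the contribution of each character non-negative, and these contributions have essentially bounded sum. The average over $j$ isolates a short list of characters that does not depend on $D$.

## 2. The main theorems and an outline of the argument

### 2.1. Statements

Write $K_{\mathbb R}=K\otimes\mathbb R$, and let $\|x\|$ be the largest absolute value of a conjugate of $x$. Put $\mathcal L=\log N$. A *region* is a convex subset of $\{x\in K_{\mathbb R}:\|x\|\le N\}$. For an element $x$ of a given fractional ideal $\mathfrak a$, we write $\Lambda(x)$ for the von Mangoldt function of the ideal $x\mathfrak a^{-1}$, with $\Lambda(0)=0$.

**Definition 2.1** (Singular series). For $1\le i\le r$, let $\psi_i:\mathbb Z^d\to\mathfrak a_i$ be an affine map to a fractional ideal of a number field $K_i$. Let $\delta_p$ be the proportion of $x\in(\mathbb Z/p\mathbb Z)^d$ for which every $\psi_i(x)\mathfrak a_i^{-1}$ is coprime to $p$. We set
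$$\mathfrak S(\psi)=\lim_{y\to\infty}\prod_{p\le y}\delta_p(1-1/p)^{-r}.$$

This is the Bateman–Horn constant of the norms of the $\psi_i$. The existence of the limit is part of each statement below. Throughout, $A>0$ is arbitrary.

**Theorem A** (Almost all lines). *For $1\le i\le r$, fix a number field $K_i$, a fractional ideal $\mathfrak a_i$ and $s_i\in\mathfrak a_i\setminus\{0\}$. Let $\Omega_i$ be regions. For all but a proportion $O(\mathcal L^{-A})$ of the tuples $(x_i)\in\prod\mathfrak a_i$ with $\|x_i\|\le N$, the maps $\psi_i(k)=x_i+ks_i$ satisfy*
$$\sum_{k\in\mathbb Z}\prod_{i=1}^r(\Lambda\mathbf 1_{\Omega_i})(\psi_i(k))=\mathfrak S(\psi)\,\#\{k:\psi_i(k)\in\Omega_i\text{ for all }i\}+O(N\mathcal L^{-A}).$$

**Theorem B** (Almost all shifts on prescribed curves). *Fix a number field $K$ of degree $n$, and polynomials $P_1,\dots,P_r\in\mathcal O_K[t]$ of degrees $d_i\ge1$. Let $\Omega_0,\dots,\Omega_r$ be regions, and let $h_i\in\mathcal O_K$ satisfy $\|h_i\|\le N$. Put $t_0=0$ and $t_i=h_i+P_i(k_i)$. For all but a proportion $O(\mathcal L^{-A})$ of the integer tuples with $1\le k_i\le N^{1/d_i}$, the maps $\psi_i(x)=x+t_i$ satisfy*
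$$\sum_{x\in\mathcal O_K}\prod_{i=0}^r(\Lambda\mathbf 1_{\Omega_i})(\psi_i(x))=\mathfrak S(\psi)\,\#\{x:\psi_i(x)\in\Omega_i\text{ for all }i\}+O(N^n\mathcal L^{-A}).$$

**Theorem C** (Triangular systems). *Let $\psi_i:\mathbb Z^d\to\mathfrak a_i$ $(1\le i\le r)$ be affine maps with $\|\psi_i(0)\|\le N$, whose linear parts $\dot\psi_i$ are fixed and have finite cokernel. Suppose that for each $i$ there is $u_i\in\mathbb Z^d$ with*
$$\dot\psi_i(u_i)\ne0,\qquad\dot\psi_j(u_i)=0\quad(j<i).$$
*Then, for every convex $\Omega\subseteq[-N,N]^d$,*
$$\sum_{x\in\Omega\cap\mathbb Z^d}\prod_{i=1}^r\Lambda(\psi_i(x))=\mathfrak S(\psi)\,\#(\Omega\cap\mathbb Z^d)+O(N^d\mathcal L^{-A}).$$
*Moreover $\mathfrak S(\psi)>0$ if every $\delta_p$ is positive.*

For $r=2$, the hypothesis of Theorem C holds in some order exactly when $\ker\dot\psi_1\ne\ker\dot\psi_2$. The remaining case contains the twin prime conjecture.

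Theorem 1.3 is the case $r=1$ of Theorem A. Indeed, $\Lambda(x)$ differs from $\Lambda(|N_{K/\mathbb Q}x|)$ only when the norm is a proper prime power, which happens at $O(N^{n/2+o(1)})$ points. Theorem 1.4 (2) is the case $r=d_1=1$ of Theorem B. For Goldbach's problem write $t_1=(x+t_1)+(-x)$; the regions allow us to require both summands to be totally positive. Theorems 1.4 (1) and 1.5 are cases of Theorem C.

### 2.2. Uniformity along lines

All three theorems follow from one estimate.

**Setting 2.2.** Fix a number field $K$ of degree $n\ge1$, a fractional ideal $\mathfrak a$, and $s\in\mathfrak a\setminus\{0\}$. Let $\mathfrak a^\vee$ be the trace dual of $\mathfrak a$, and give $K_{\mathbb R}/\mathfrak a^\vee$ its Haar probability measure. For a finitely supported $F:\mathfrak a\to\mathbb C$, put
$$\widehat F(\xi)=\sum_xF(x)e(-\operatorname{Tr}x\xi),\qquad\|F\|_2^2=N^{-n}\sum_x|F(x)|^2.$$

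**Definition 2.3** (The line seminorm). A *slab* is a set $\{\xi:\|\operatorname{Tr}(s\xi)-\theta\|_{\mathbb R/\mathbb Z}\le1/N\}$ with $\theta\in\mathbb R$. We define
$$\|F\|_*^2=\sup_{\text{slabs }\mathcal S}N^{-n}\int_{\mathcal S}|\widehat F(\xi)|^2\,d\xi.$$

Let $\kappa$ be the residue of $\zeta_K$ at $1$. For an integral ideal $\mathfrak q$, the Ramanujan sum
$$c_{\mathfrak q}(x)=\sum_{\mathfrak d\mid\mathfrak q,\ x\in\mathfrak d\mathfrak a}\mu(\mathfrak q\mathfrak d^{-1})\,\mathbf N\mathfrak d$$
is the sum of the $\varphi(\mathfrak q)$ additive characters of $\mathfrak a$ with conductor $\mathfrak q$. Our model for $\Lambda$ is
$$\Lambda_Q(x)=\frac1\kappa\sum_{\mathbf N\mathfrak q\le Q}\frac{\mu(\mathfrak q)}{\varphi(\mathfrak q)}c_{\mathfrak q}(x).$$

**Theorem 2.4** (Uniformity along lines). *For every $A>0$ there is $A_0$ such that, for $\mathcal L^{A_0}\le Q\le N^{1/100}$ and every region $\Omega$,*
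$$\|(\Lambda-\Lambda_Q)\mathbf 1_\Omega\|_*\ll\mathcal L^{-A}.$$

### 2.3. Outline and organization

Vaughan's identity reduces Theorem 2.4 to a bound for functions $f(x)=\sum_{ml=x}\alpha(m)\beta(l)$. Suppose that $s=1$ and that $f$ has large mass on a slab.

**Step 1.** The function $f$ correlates with its translates by $jk$. Here $j$ is a prime of logarithmic size and $k$ runs over a large difference set. This correlation is a sum over pairs of vectors with determinant $jk$.

**Step 2.** The Cauchy–Schwarz inequality removes one vector. Two of its neighbours have determinant $kD$, where $D$ now ranges over an $n$-dimensional box. They are also congruent modulo $D$ up to a rational factor.

**Step 3.** We detect this congruence by multiplicative characters. For most $D$, the rational integers fill nearly all of the residue ring. Hence the large sieve leaves only a few characters.

**Step 4.** Some fixed twist of $f$ is now biased in many directions. It therefore has a large Fourier coefficient, which contradicts the classical bound for bilinear exponential sums.

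**Plan.** Section 3 collects known facts, and Section 4 gives the basic properties of the line seminorm. Section 5 carries out Steps 1–4. Theorem 2.4 is proved in Section 6, and Theorems A–C in Section 7.

**Notation.** We write $e(t)=e^{2\pi it}$, $\mathbf N$ for the ideal norm, and $\mathbb E$ for an average. For $x\in\mathfrak a\setminus\{0\}$, let $\tau(x)$ be the number of divisors of $x\mathfrak a^{-1}$. The parameter $N$ is a large integer. Replacing it by a constant multiple changes $\|\cdot\|_*$ by a bounded factor, and we do so freely.

The letter $C$ denotes a constant that depends only on the degrees and numbers of the objects involved; it may change from line to line. Implied constants may also depend on $A$ and on the fixed data. They do not depend on regions or constant terms. Because of Siegel's theorem, they are ineffective.

## 3. Preliminaries

We use Setting 2.2. Everything in this section is known.

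### 3.1. Counting elements

Distinct points of a coset of a fractional ideal $\mathfrak g$ are at distance at least $(\mathbf N\mathfrak g)^{1/n}$. Therefore
$$\#\{x\in b+\mathfrak g:\|x\|\le Y\}\ll1+\frac{Y^n}{\mathbf N\mathfrak g},\qquad\#\{x\in\mathfrak g:0<\|x\|\le Y\}\ll\frac{Y^n}{\mathbf N\mathfrak g}.\tag{3.1}$$

Every principal ideal has a *balanced* generator, that is, one whose conjugates all have comparable absolute values. An element of a fixed fractional ideal $\mathfrak b$ has $O((\log Y)^{n-1})$ associates of size at most $Y$. See [KMMSY, §4] for both facts. Summing over ideals gives, for integral $\mathfrak g$, fixed $p$ and $Y\ge2$,
$$\sum_{\substack{x\in\mathfrak g\mathfrak b\\0<\|x\|\le Y}}\frac1{|N_{K/\mathbb Q}x|}\ll\frac{(\log Y)^n}{\mathbf N\mathfrak g},\qquad\sum_{\substack{x\in\mathfrak b\\0<\|x\|\le Y}}\tau(x)^p\ll Y^n(\log Y)^{C_p}.\tag{3.2}$$

We have $\Lambda_Q(x)\ll\tau(x)\log2Q$ for $x\ne0$, and $\Lambda_Q(0)\ll Q$. So the mean of $|\Lambda_Q|^p$ on $\|x\|\ll N$ is $O(\mathcal L^{C_p})$ whenever $Q^p\le N$.

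### 3.2. The Möbius function

**Lemma 3.1.** *Fix $A>0$ and a fractional ideal $\mathfrak b$.*

1. *For a positive integer $q\le(\log Y)^A$, an element $b\in\mathfrak b$, and a cube $\mathcal B\subseteq\{\|x\|\le Y\}$,*
$$\sum_{0\ne x\in\mathcal B\cap(b+q\mathfrak b)}\mu(x\mathfrak b^{-1})\ll Y^n(\log Y)^{-A}.$$
2. *For $\mathbf N\mathfrak q\le(\log Y)^A$,*
$$\sum_{\substack{\mathbf N\mathfrak d\le Y\\\mathfrak q\mid\mathfrak d}}\frac{\mu(\mathfrak d)}{\mathbf N\mathfrak d}\ll(\log Y)^{-A},\qquad-\sum_{\substack{\mathbf N\mathfrak d\le Y\\\mathfrak q\mid\mathfrak d}}\frac{\mu(\mathfrak d)\log\mathbf N\mathfrak d}{\mathbf N\mathfrak d}=\frac{\mu(\mathfrak q)}{\kappa\varphi(\mathfrak q)}+O((\log Y)^{-A}).$$

These are the Möbius forms of Mitsui's prime number theorem [Mit56, Kai22] and of the prime ideal theorem.

We recall the standard derivation of (1). Pass to classes modulo $q^2$ and factor out the common divisor with $q$; this reduces to a coprime class. Smooth the indicator function of the cube, sum over units, and expand in Hecke characters $\psi$. Up to a negligible error, the conductors, the archimedean parameters and the total size of the coefficients are all $(\log Y)^{O_A(1)}$. For such $\psi$, the classical zero-free region and Siegel's theorem, applied to $1/L(s,\psi)$, save any power of $\log Y$ in $\sum\mu\psi$. Part (2) follows in the same way from $1/\zeta_K(s)$.

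### 3.3. Exponential sums

**Lemma 3.2** (Vinogradov and Weyl; see [GT12, §§3–4]). *Let $0<\varepsilon<1/2$.*

1. *Let $\rho\le\varepsilon^C$ and $T\ge\varepsilon^{-C}$. Suppose that $\|t\gamma+\gamma'\|_{\mathbb R/\mathbb Z}\le\rho$ for at least $\varepsilon T$ integers $|t|\le T$. Then $\|q\gamma\|_{\mathbb R/\mathbb Z}\le\varepsilon^{-C}\rho/T$ for some integer $1\le q\le\varepsilon^{-C}$.*
2. *Let $g(t)=\gamma t^d+\cdots$ be a real polynomial with $|\mathbb E_{1\le k\le T}e(g(k))|\ge\varepsilon$. Then $\|q\gamma\|_{\mathbb R/\mathbb Z}\le\varepsilon^{-C}T^{-d}$ for some integer $1\le q\le\varepsilon^{-C}$.*

We also use the large sieve [IK04, Chapter 7] in two forms. If $\mathbb R/\mathbb Z$ is divided into $N$ equal arcs $I$, then
$$\sum_I\sup_{t\in I}\Bigl|\sum_{|k|\ll N}c_ke(kt)\Bigr|^2\ll N\sum_k|c_k|^2.\tag{3.3}$$
For primitive Dirichlet characters $\psi$,
$$\sum_{\operatorname{cond}\psi\le R}\Bigl|\sum_{m\le Y}b_m\psi(m)\Bigr|^2\ll(R^2+Y)\sum_m|b_m|^2.\tag{3.4}$$

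## 4. The line seminorm

We continue with Setting 2.2. The seminorm $\|\cdot\|_*$ is at most $\|\cdot\|_2$. It is unchanged when $F$ is multiplied by an additive character.

**Lemma 4.1.** *Let $F,G:\mathfrak a\to\mathbb C$ be finitely supported, and let $1/N<\varepsilon<1/2$.*

1. *For all complex numbers $c_k$,*
$$N^{-n}\sum_x\Bigl|\sum_{|k|\ll N}c_kF(x+ks)\Bigr|^2\ll N\|F\|_*^2\sum_k|c_k|^2.$$
2. *Let $P\in\mathfrak a[t]$ have degree $d\ge1$ and leading coefficient $s$. Then*
$$\mathbb E_{1\le k\le N^{1/d}}\Bigl|N^{-n}\sum_xF(x+P(k))G(x)\Bigr|^2\ll\|G\|_2^2\,\|F\|_2\bigl(\varepsilon\|F\|_2+\varepsilon^{-C}\|F\|_*\bigr).$$
3. *Suppose that $\sum|F|^4\ll N^n\mathcal L^C$. Let $g(x)$ be $\mathbf 1_\Omega(x)$ or $\mathbf 1_{\Omega\setminus\{0\}}(x)\log\mathbf N(x\mathfrak a^{-1})$, where $\Omega$ is a region. Then*
$$\|Fg\|_*\ll\mathcal L^C\bigl(\varepsilon^{1/4}+\varepsilon^{-C}\|F\|_*\bigr).$$

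*Proof.* For (1), apply Plancherel's formula, split the integral into $N$ slabs, and use (3.3).

For (2), let $d\nu=N^{-n}|\widehat F(\xi)\widehat G(-\xi)|\,d\xi$. The total mass of $\nu$ is at most $\|F\|_2\|G\|_2$, and each slab has mass at most $\|F\|_*\|G\|_2$. The left side is at most
$$\iint\bigl|\mathbb E_ke\bigl(\operatorname{Tr}(P(k)(\xi-\xi'))\bigr)\bigr|\,d\nu(\xi)\,d\nu(\xi').$$
For fixed $\xi'$, Lemma 3.2 (2) shows that the integrand is below $\varepsilon$ outside $O(\varepsilon^{-C})$ slabs. This proves (2).

For (3), smooth $g$ within distance $\varepsilon N$ of $\partial\Omega$ and of the set where some conjugate vanishes. This changes $O(\varepsilon N^n)$ values by $O(\mathcal L)$. By Hölder's inequality, it changes $Fg$ by $O(\varepsilon^{1/4}\mathcal L^C)$ in $\|\cdot\|_2$. The smoothed function is a superposition of additive characters of total weight $O(\varepsilon^{-C}\mathcal L)$. Now apply the triangle inequality. ∎

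## 5. The bilinear estimate

**Setting 5.1.** Assume Setting 2.2 with $s=1$, so that $\mathbb Z\subseteq\mathfrak a$. Fix a factorization $\mathfrak a=\mathfrak b\mathfrak c$ into fractional ideals, and constants $0<\eta<1/2$ and $A_1\ge1$. Put $J=\mathcal L^{A_1}$. Let $M,L\ge N^\eta$ satisfy $ML\asymp N$.

Let $\alpha:\mathfrak b\to\mathbb C$ and $\beta:\mathfrak c\to\mathbb C$ be bounded by $1$. Suppose that $\alpha$ is supported on $0<\|m\|\le M$. Suppose that $\beta$ is supported on elements $l$ for which $l\mathfrak c^{-1}$ is prime and every conjugate has absolute value $\asymp L$. Put
$$f(x)=\sum_{ml=x}\alpha(m)\beta(l).$$

Each prime ideal arises from $O(1)$ such $l$, so $f(x)\ll\tau(x)$.

**Theorem 5.2.** *There are $c,B,C>0$, depending only on $n$, with the following property. Suppose that*
$$\Bigl|\sum_{m\in b+q\mathfrak b}\alpha(m)e(\operatorname{Tr}my)\Bigr|\le J^{-B}M^n\tag{5.1}$$
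*for all $b\in\mathfrak b$, all integers $1\le q\le J^B$, and all $y\in K_{\mathbb R}$ with $\|y\|\le J^B/M$. Then $\|f\|_*\ll J^{-c}\mathcal L^C$.*

The proof occupies this section. We write $X\lessapprox Y$ if $X\ll_\varepsilon J^\varepsilon\mathcal L^{C_\varepsilon}Y$ for every $\varepsilon>0$, with $C_\varepsilon$ independent of $A_1$. We put $\delta=1/(100n^2)$.

### 5.1. Passing to determinants

For $v=(m,l)$ and $v'=(m',l')$ in $\mathfrak b\times\mathfrak c$, put
$$[v,v']=ml'-m'l,\qquad a(v)=\alpha(m)\overline{\beta(l)}.$$
Let $\mathcal V$ be the support of $a$; it has $O(N^n)$ elements. Expanding both sides gives
$$\sum_xf(x+t)\overline{f(x)}=\sum_{[v,v']=t}a(v)\overline{a(v')}.\tag{5.2}$$

**Lemma 5.3.** *Let $t\in\mathfrak a\setminus\{0\}$ and $\lambda\in\mathcal O_K$, and let $\mathfrak q$ be an integral ideal with $\mathbf N\mathfrak q\ll J^n$. The number of pairs $v\in\mathcal V$, $v'=(m',l')\in\mathfrak b\times\mathfrak c$ with*
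$$\|m'\|\ll M,\qquad\|l'\|\ll L,\qquad[v,v']=t,\qquad v'-\lambda v\in\mathfrak q\mathfrak b\times\mathfrak q\mathfrak c$$
*is $O(N^n\mathcal L^n\tau(t)/\mathbf N\mathfrak q)$.*

*Proof.* The argument is symmetric in the two coordinates, so suppose $M\le L$. The ideal $\mathfrak g=(m,m')\mathfrak b^{-1}$ divides $t\mathfrak a^{-1}$.

Given $m$ and $m'$, the equation determines $l$ modulo $m\mathfrak b^{-1}\mathfrak g^{-1}\mathfrak c$, and then $l$ determines $l'$. Since $M\le L$, (3.1) gives $O(L^n\mathbf N\mathfrak g/|N_{K/\mathbb Q}m|)$ choices of $l$. Given $m$, there are $O(M^n/\mathbf N\mathfrak q)$ choices of $m'$. Sum over $m\in\mathfrak g\mathfrak b$ using (3.2), and then over $\mathfrak g$. ∎

Fix a slab with centre $\theta$, and let $I$ be the integral of $N^{-n}|\widehat f|^2$ over it. Let $\mathcal J$ be the set of primes in $(J,2J]$. For large $N$ these are unramified in $K$ and coprime to $\mathfrak a$. Put
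$$\mathcal K=\Bigl\{k\in\mathbb Z:1\le k\le\frac N{100J},\ \|k\theta\|_{\mathbb R/\mathbb Z}\le\frac1{100J}\Bigr\}.$$
The pigeonhole principle gives $\#\mathcal K\gg N/J^2$.

From now on, $\mathbb E_k$ denotes the average over $k=k_1-k_2$ with $k_1,k_2\in\mathcal K$. Each value of $k$ has probability $O(J^2/N)$. Hölder's inequality with a large exponent therefore gives
$$\mathbb E_k\,\mathbf 1_{k\ne0}\,\tau(k)\lessapprox1.\tag{5.3}$$

For $D\in\mathfrak a$, define
$$T_DF(x)=\mathbb E_{k_1\in\mathcal K}F(x+k_1D).$$
This operator multiplies $\widehat F(\xi)$ by $\Phi(\operatorname{Tr}D\xi)$, where $\Phi(t)=\mathbb E_{k_1\in\mathcal K}e(k_1t)$.

On the slab, $\|jk_1\operatorname{Tr}\xi\|_{\mathbb R/\mathbb Z}\le1/25$ for all $j\in\mathcal J$ and $k_1\in\mathcal K$. Thus $|\Phi(j\operatorname{Tr}\xi)|\ge1/2$ there, and (5.2) gives
$$I\ll\mathbb E_{j\in\mathcal J}\|T_jf\|_2^2=N^{-n}\,\mathbb E_k\,\mathbb E_j\sum_{[v_0,v]=kj}a(v_0)\overline{a(v)}.\tag{5.4}$$

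For $k\ne0$, let $\mathcal V_k$ consist of the $(m,l)\in\mathcal V$ with $l\mathfrak c^{-1}\nmid k$. Put $\mathcal V_0=\varnothing$. In a sum such as (5.4), call a term *degenerate* if one of its two vectors lies outside $\mathcal V_k$.

Degenerate terms are negligible. Those with $k=0$ contribute $O(\mathcal L^C/\#\mathcal K)$. For $k\ne0$, only $O(1)$ values of $l$ are excluded, since $L\ge N^\eta$. For each of them, the divisor bound shows that an equation $m_0l-ml_0=t$ has $O(M^nN^{o(1)})$ solutions. Hence all degenerate terms together contribute $O(N^{-\eta/2})$. The same holds with $kD$ in place of $kj$, for any $\|D\|\ll J$.

### 5.2. Changing the direction

For $k\ne0$, the relation $[v,v']\in k\mathfrak a$ is an equivalence relation on $\mathcal V_k$. Indeed, it says that $m/l\equiv m'/l'$ modulo $k\mathfrak b\mathfrak c^{-1}$, locally at each prime dividing $k$. In the non-degenerate part of (5.4), all the $v$ attached to a given $v_0$ lie in one equivalence class $\mathcal C$.

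Choose a fixed smooth function $w_0\ge0$, compactly supported in $K_{\mathbb R}\times K_{\mathbb R}^\times$, such that $w(m,l)=w_0(m/M,l/L)$ is at least $1$ on $\mathcal V$. The Cauchy–Schwarz inequality in $(k,v_0)$ gives
$$I^2\ll\Sigma+N^{-\eta},\qquad\Sigma=N^{-n}\,\mathbb E_k\sum_{v_0\in\mathfrak b\times\mathfrak c}w(v_0)\sum_{\mathcal C}\Bigl|\mathbb E_j\sum_{\substack{v\in\mathcal C\\ [v_0,v]=kj}}a(v)\Bigr|^2.\tag{5.5}$$

On expanding the square, we obtain
$$\Sigma=N^{-n}\,\mathbb E_k\,\mathbb E_{j_1,j_2}\sum_{D\in\mathfrak a}\ \sum_{v_0,v_1,v_2}w(v_0)\,a(v_1)\overline{a(v_2)}.$$
Here $v_i=(m_i,l_i)$, the vectors $v_1,v_2$ lie in $\mathcal V_k$, and
$$[v_0,v_1]=kj_1,\qquad[v_0,v_2]=kj_2,\qquad[v_1,v_2]=kD.\tag{5.6}$$
The linear relation among three vectors in $K^2$ reads
$$Dv_0=j_2v_1-j_1v_2.\tag{5.7}$$
Its second coordinate shows that $\|D\|\ll J$.

Put $\mathfrak q_D=D\mathcal O_K\cap\mathcal O_K$. For $D\ne0$ we have $D\in\mathfrak q_D\mathfrak a$ and $\mathbf N\mathfrak q_D\asymp|N_{K/\mathbb Q}D|$. Call $D$ *good* if

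- every conjugate of $D$ has absolute value at least $J^{1-\delta}$, and
- the squarefull part of the integer $\mathbf N\mathfrak q_D$ is at most $J^\delta$.

There are $O(Y^{1/2+\varepsilon})$ ideals with squarefull norm at most $Y$. So (3.1) shows that only $O(J^{n-\delta/3})$ of our $D$ fail to be good.

**Lemma 5.4.** *The terms of $\Sigma$ in which $D$ is not good, or $j_1$ is not coprime to $\mathfrak q_D$, contribute $\lessapprox J^{-\delta/3}$.*

*Proof.* Fix $k,j_1,j_2,D$, and put $\mathfrak j=j_1\mathcal O_K+\mathfrak q_D$. By (5.7), the pair $(v_1,v_0)$ determines $v_2$. Since $D$ is invertible modulo $j_1\mathfrak j^{-1}$, (5.7) also gives $v_0\equiv\lambda v_1$ modulo this ideal, for a fixed $\lambda$. By Lemma 5.3, the number of triples is
$$\ll N^n\mathcal L^n\,\tau(k)\,\mathbf N\mathfrak j\,J^{-n}.$$

By (5.3), the terms with $\mathfrak j=\mathcal O_K$ and $D$ not good contribute $\lessapprox J^{-\delta/3}$.

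Suppose that $\mathfrak j\ne\mathcal O_K$. By (5.7), $\mathfrak j$ divides $j_2l_1\mathfrak c^{-1}$. The prime $l_1\mathfrak c^{-1}$ has norm much larger than $J^n$, so $j_1=j_2$. This event has probability $\lessapprox J^{-1}$. For fixed $j_1$, the sum of $\mathbf N\mathfrak j$ over all $\|D\|\ll J$ is $O(J^n)$ by (3.1). These terms therefore contribute $\lessapprox J^{-1}$. ∎

### 5.3. Separating the variables

Let $D$ be good, and write $\mathfrak q=\mathfrak q_D$. Given $v_1,v_2\in\mathcal V$ with $[v_1,v_2]=kD$, equation (5.7) defines a vector $v_0\in K^2$ satisfying (5.6). We claim that $v_0\in\mathfrak b\times\mathfrak c$ if and only if
$$j_2l_1\equiv j_1l_2\pmod{\mathfrak q\mathfrak c}.\tag{5.8}$$

Indeed, (5.8) is equivalent to $l_0\in\mathfrak c$. If it holds, then $m_0l_1=kj_1+m_1l_0\in\mathfrak a$. So $m_0\in\mathfrak b$ locally at every prime other than $l_1\mathfrak c^{-1}$. At that prime $D$ is a unit, and $Dm_0\in\mathfrak b$. This proves the claim.

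Fix $l_*$ in the support of $\beta$. For $l$ in this support, $l/l_*$ is a unit at all primes of norm $O(J^n)$. For a character $\chi$ of $(\mathcal O_K/\mathfrak q)^\times$, write $\chi(l)$ for $\chi(l/l_*)$. The condition that $j_1$ is coprime to $\mathfrak q$ and (5.8) holds has indicator function
$$\frac1{\varphi(\mathfrak q)}\sum_{\chi\bmod\mathfrak q}\chi(j_2)\chi(l_1)\overline{\chi(j_1)\chi(l_2)}.$$
Since $D$ is good, $\varphi(\mathfrak q)^{-1}\lessapprox J^{-n+n\delta}$.

By (5.7), the weight $w(v_0)$ is a smooth function of
$$z=(m_1/M,\ m_2/M,\ l_1/L,\ l_2/L,\ j_1/J,\ j_2/J),$$
which lies in a fixed compact subset of $\mathbb R^{4n+2}$. Its derivatives of order $i$ are $O_i(J^{i\delta})$, because $\|J/D\|\le J^\delta$. Multiplying by a fixed cutoff and taking a Fourier series gives
$$w(v_0)=\sum_\nu\gamma_D(\nu)e(\nu\cdot z),\qquad\gamma_D(\nu)\ll_i(1+|\nu|J^{-\delta})^{-i}\quad\text{for every }i.\tag{5.9}$$
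Here $\nu$ runs over a fixed lattice.

Insert both expansions into the remaining part of $\Sigma$, and restore the degenerate terms. This costs $O(J^CN^{-\eta/2})$.

For fixed $D,\chi,\nu$, the averages over $j_1$ and $j_2$ now separate from the other variables. The average over $j_1$ has modulus at most $1$. The average over $j_2$ has the form
$$P(\chi)=\mathbb E_{j\in\mathcal J}\,\chi(j)e(uj),$$
where $u\in\mathbb R$ depends only on $\nu$.

As in (5.2), what remains is
$$N^{-n}\,\mathbb E_k\sum_xF_1(x+kD)\overline{F_2(x)}=N^{-n}\sum_xT_DF_1(x)\,\overline{T_DF_2(x)},$$
where each of $F_1,F_2$ has the form
$$F_\chi(x)=\sum_{ml=x}\alpha(m)e(\operatorname{Tr}my)\,\beta'(l)\overline{\chi(l)}.\tag{5.10}$$
In (5.10), $\|y\|\ll|\nu|/M$ and $|\beta'|=|\beta|$. **Neither $y$ nor $\beta'$ depends on $D$ or $\chi$.** We bound the inner product by $\|T_DF_1\|_2^2+\|T_DF_2\|_2^2$.

The next lemma says that all the characters modulo $\mathfrak q_D$ together contribute no more than the trivial bound for a single one.

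**Lemma 5.5.** *For every good $D$ and every $\nu$,*
$$\sum_{\chi\bmod\mathfrak q_D}\|T_DF_\chi\|_2^2\lessapprox1.$$

*Proof.* By orthogonality, the left side is at most
$$\varphi(\mathfrak q)N^{-n}\,\mathbb E_k\,\#\{(v_1,v_2)\in\mathcal V^2:[v_1,v_2]=kD,\ l_1\equiv l_2\bmod\mathfrak q\mathfrak c\}.$$
The value $k=0$ contributes $O(J^n\mathcal L^C/\#\mathcal K)=O(1)$. Since $kD\in\mathfrak q\mathfrak a$ and $l_1\mathfrak c^{-1}$ is coprime to $\mathfrak q$, the two conditions force $m_1\equiv m_2\bmod\mathfrak q\mathfrak b$. For $k\ne0$, apply Lemma 5.3 with $\lambda=1$, together with (5.3) and $\tau(D)\lessapprox1$. ∎

By this lemma and (5.9), the frequencies $|\nu|>J$ contribute $\lessapprox J^{-1}$. The bounds in (5.9) sum to $O(J^{(4n+2)\delta})$. Hence
$$\Sigma\lessapprox J^{-\delta/3}+J^{(5n+2)\delta}\max\ J^{-n}\sum_{D\text{ good}}\ \sum_{\chi\bmod\mathfrak q_D}|P(\chi)|\,\|T_DF_\chi\|_2^2.\tag{5.11}$$
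The maximum is over $|\nu|\le J$ and the two choices $F_1,F_2$. We fix such a choice.

### 5.4. Exceptional characters

Call a character $\chi$ modulo $\mathfrak q_D$, with $D$ good, *exceptional* if $|P(\chi)|>J^{-1/(8n)}$. The function $F_\chi$ depends only on the primitive character that induces $\chi$.

**Lemma 5.6.** *As $D$ ranges over all good elements, the exceptional characters are induced by $\lessapprox J^{1/2+2\delta}$ primitive characters in total.*

*Proof.* The restriction of $\chi$ to $\mathbb Z$ is a Dirichlet character modulo $\mathbf N\mathfrak q_D$. It is induced by a primitive character $\psi$ of conductor $O(J^n)$. The two agree on all but $O(1)$ primes of $\mathcal J$, so $|P(\psi)|\gg J^{-1/(8n)}$.

Apply (3.4) to $P(\psi)^{2n}$. This sum has length at most $(2J)^{2n}$, and it has at most $(\#\mathcal J)^{2n}$ non-zero coefficients, each $O((\#\mathcal J)^{-2n})$. We get
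$$\sum_{\operatorname{cond}\psi\ll J^n}|P(\psi)|^{4n}\ll(J/\#\mathcal J)^{2n}\lessapprox1.$$
There are therefore $\lessapprox J^{1/2}$ possibilities for $\psi$.

Write $\mathfrak q_D=\mathfrak q_1\mathfrak q_2$, where $\mathbf N\mathfrak q_2$ is the squarefull part of $\mathbf N\mathfrak q_D$. Factor $\chi=\chi_1\chi_2$ accordingly. There are $O(J^{2\delta})$ choices of $(\mathfrak q_2,\chi_2)$.

Since $\mathbf N\mathfrak q_1$ is squarefree, $\mathcal O_K/\mathfrak q_1\cong\mathbb Z/(\mathbf N\mathfrak q_1)\mathbb Z$. Thus the norm of the conductor of $\chi_1$ is the part of $\operatorname{cond}\psi$ coprime to $\mathbf N\mathfrak q_2$. There are $\lessapprox1$ ideals with this norm. Once the conductor is chosen, $\psi$ determines the primitive character inducing $\chi_1$. ∎

### 5.5. One function in many directions

**Lemma 5.7.** *If $B$ is large enough in terms of $n$, each function $F=F_\chi$ in (5.11) satisfies*
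$$J^{-n}\sum_{D\in\mathfrak a,\ \|D\|\ll J}\|T_DF\|_2^2\lessapprox J^{-1}.$$

*Proof.* Put $\varepsilon=J^{-2n^2-1}$. We first show that
$$|\widehat F(\xi)|\le\varepsilon N^n\quad\text{for all }\xi.\tag{5.12}$$

Suppose that this fails at $\xi$. Fix $\mathbb Z$-bases $(b_i)$ of $\mathfrak b$ and $(c_i)$ of $\mathfrak c$. Apply the Cauchy–Schwarz inequality in $l$, and extend $l$ to a coordinate box of side $O(L)$. This gives
$$\sum_{\|m\|,\|m'\|\le M}\Bigl|\sum_le\bigl(\operatorname{Tr}((m-m')l\xi)\bigr)\Bigr|\gg\varepsilon^2M^{2n}L^n.$$
Consequently there are $\gg\varepsilon^2M^n$ elements $m\in\mathfrak b$ with $\|m\|\le2M$ and
$$\|\operatorname{Tr}(mc_i\xi)\|_{\mathbb R/\mathbb Z}\ll\varepsilon^{-2}/L\quad\text{for all }i.$$

For each $i'$, some line in direction $b_{i'}$ contains $\gg\varepsilon^2M$ of these $m$. Apply Lemma 3.2 (1) on these lines and multiply the resulting denominators. We obtain $q\ll\varepsilon^{-C}$ with
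$$\|q\operatorname{Tr}(b_{i'}c_i\xi)\|_{\mathbb R/\mathbb Z}\ll\varepsilon^{-C}/N\quad\text{for all }i,i'.$$
The products $b_{i'}c_i$ generate $\mathfrak a$ as a group. Hence $\xi=\xi_0+\xi_1$, with $q\xi_0\in\mathfrak a^\vee$ and $\|\xi_1\|\ll\varepsilon^{-C}/N$.

For each $l$, split the sum over $m$ into classes modulo $q\mathfrak b$, and apply (5.1) at the frequency $y-l\xi_1$. For large $B$ this gives $\widehat F(\xi)\ll q^nJ^{-B}N^n=o(\varepsilon N^n)$, a contradiction. This proves (5.12).

Now let $E=\{t\in\mathbb R/\mathbb Z:|\Phi(t)|^2>1/J\}$. By Parseval's identity, $E$ has measure at most $J/\#\mathcal K\ll J^3/N$. Let $\Xi$ be the set of $\xi$ for which there are linearly independent $D_1,\dots,D_n$ in our range with $\operatorname{Tr}(D_i\xi)\in E$ for all $i$.

For fixed $D_1,\dots,D_n$, the map $\xi\mapsto(\operatorname{Tr}D_i\xi)_i$ is a surjective homomorphism onto $(\mathbb R/\mathbb Z)^n$. It therefore preserves Haar measure. It follows that $\Xi$ has measure $O(J^{n^2+3n}N^{-n})$.

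If $\xi\notin\Xi$, the $D$ with $\operatorname{Tr}(D\xi)\in E$ lie in a hyperplane, so there are $O(J^{n-1})$ of them. Hence $J^{-n}\sum_D|\Phi(\operatorname{Tr}D\xi)|^2\ll1/J$ outside $\Xi$. Plancherel's formula and (5.12) now give
$$J^{-n}\sum_D\|T_DF\|_2^2\ll J^{-1}\|F\|_2^2+J^{n^2+3n}\varepsilon^2\lessapprox J^{-1}.\qquad∎$$

*Proof of Theorem 5.2.* In (5.11), use Lemma 5.5 for the characters that are not exceptional. Group the others by the primitive characters inducing them, and use Lemmas 5.6 and 5.7. Since $(5n+2)\delta\le7/(100n)$, we obtain
$$\Sigma\lessapprox J^{-\delta/3}+J^{(5n+2)\delta}\bigl(J^{-1/(8n)}+J^{-1/2+2\delta}\bigr)\ll J^{-\delta/3}.$$
By (5.5), $I\lessapprox J^{-\delta/6}$, uniformly in the slab. The theorem follows with $c=\delta/13$. ∎

## 6. Proof of Theorem 2.4

Replacing $\mathfrak a$ by $s^{-1}\mathfrak a$, we may assume that $s=1$. Put $U=N^{1/100}$. Vaughan's identity, on the monoid of integral ideals, is
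$$\Lambda=\Lambda_{\le U}+\bigl(\mu_{\le U}*\log\mathbf N-\mu_{\le U}*\Lambda_{\le U}*1\bigr)+(\mu_{>U}*1)*\Lambda_{>U}.\tag{6.1}$$
The subscripts restrict the norm, and we evaluate at $x\mathfrak a^{-1}$.

On $\Omega$, the first term is supported on $O(U\mathcal L^C)$ points. The part of the last term coming from proper prime powers in $\Lambda_{>U}$ is supported on $O(N^nU^{-1/3})$ points, by (3.1). By (3.2) and Hölder's inequality, both have $\|\cdot\|_2\ll\mathcal L^{-A}$. We discard them.

### 6.1. The linear terms

Fix a smooth compactly supported function $W$ on $K_{\mathbb R}$ that equals $1$ on $\|x\|\le1$.

**Lemma 6.1.** *If $\gamma(\mathfrak q)\ll\mathcal L^2$ is supported on $\mathbf N\mathfrak q\le U^2$, then*
$$\Bigl\|W(\cdot/N)\sum_{\mathfrak q}\gamma(\mathfrak q)c_{\mathfrak q}\Bigr\|_*^2\ll\sum_{\mathfrak q}|\gamma(\mathfrak q)|^2(\mathbf N\mathfrak q)^{1-1/n}+N^{-1}.$$

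*Proof.* Expand each $c_{\mathfrak q}$ into characters $e(\operatorname{Tr}x\xi_0)$. The difference of two of these frequencies has order at most $U^4$, so distinct frequencies are $\gg U^{-4}$ apart.

The Fourier transform of $W(x/N)e(\operatorname{Tr}x\xi_0)$ has square integral $O(N^n)$. At distance more than $N^{-1/2}$ from $\xi_0$, it is smaller than any power of $1/N$. So it suffices to count, for each $\mathfrak q$, the $\xi_0$ for which $\operatorname{Tr}\xi_0$ is within $O(N^{-1/2})$ of a given $\theta$.

Let $q\le U^2$ be the order of $1$ in $\mathfrak a/\mathfrak q\mathfrak a$. Then $\operatorname{Tr}\xi_0\in q^{-1}\mathbb Z/\mathbb Z$, so at most one value qualifies. That value is taken by $\mathbf N\mathfrak q/q$ characters of $\mathfrak a/\mathfrak q\mathfrak a$. Finally, $q\in\mathfrak q\mathfrak a$ gives $q\gg(\mathbf N\mathfrak q)^{1/n}$. ∎

For $x\ne0$, the bracket in (6.1) equals $G_1(x)\log\mathbf N(x\mathfrak a^{-1})+G_2(x)$, where
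$$G_i(x)=\sum_{\mathfrak d:\ x\in\mathfrak d\mathfrak a}\lambda_i(\mathfrak d),\qquad\lambda_1=\mu_{\le U},\qquad\lambda_2=-\mu_{\le U}\log\mathbf N-\mu_{\le U}*\Lambda_{\le U}.$$
The point $x=0$ is negligible. Since $\mathbf N\mathfrak d\cdot\mathbf 1_{\mathfrak d\mathfrak a}=\sum_{\mathfrak q\mid\mathfrak d}c_{\mathfrak q}$, we have
$$G_i=\sum_{\mathbf N\mathfrak q\le U^2}\gamma_i(\mathfrak q)c_{\mathfrak q},\qquad\gamma_i(\mathfrak q)=\sum_{\mathfrak q\mid\mathfrak d}\frac{\lambda_i(\mathfrak d)}{\mathbf N\mathfrak d}\ll\frac{\mathcal L^2}{\mathbf N\mathfrak q}.$$

Put $Q_0=\mathcal L^{A_0}$. For $\mathbf N\mathfrak q\le Q_0$, Lemma 3.1 (2) gives
$$\gamma_1(\mathfrak q)\ll Q_0^{-2},\qquad\gamma_2(\mathfrak q)=\frac{\mu(\mathfrak q)}{\kappa\varphi(\mathfrak q)}+O(Q_0^{-2}).$$
For the convolution in $\lambda_2$, we fixed the argument $\mathfrak e$ of $\Lambda$ and applied that lemma to $\mathfrak q(\mathfrak q+\mathfrak e)^{-1}$.

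By Lemma 6.1, both $W(\cdot/N)G_1$ and $W(\cdot/N)(G_2-\Lambda_Q)$ have seminorm $O(\mathcal L^2Q_0^{-1/(2n)})$. Take $A_0$ large and apply Lemma 4.1 (3). On $\Omega$, the bracket in (6.1) then differs from $\Lambda_Q$ by $O(\mathcal L^{-A})$ in $\|\cdot\|_*$.

### 6.2. The bilinear term

Sort the primes $\mathfrak p$ in the last term of (6.1) by ideal class and dyadic size. For each class, fix $\mathfrak c$ with $\mathfrak p\mathfrak c$ principal, and choose a balanced generator $l$ of $\mathfrak p\mathfrak c$. Put $\mathfrak b=\mathfrak a\mathfrak c^{-1}$.

On $\Omega$, the term becomes a sum of $O(\mathcal L)$ functions $\sum_{ml=x}\alpha_0(m)\beta(l)$, with coefficients $O(\mathcal L)$. Here $\beta,M,L$ are as in Setting 5.1 with $\eta=1/(200n)$, and
$$\alpha_0(m)=(\mu_{>U}*1)(m\mathfrak b^{-1})\,\mathbf 1_{0<\|m\|\le M},\qquad|\alpha_0(m)|\le\tau(m).$$

We claim that for $\alpha_0$ the sum in (5.1) is $O(M^n\mathcal L^{-A'})$, for every $A'$. Write $m\mathfrak b^{-1}=\mathfrak d\mathfrak e$, where $\mathfrak d$ is the argument of $\mu$, and fix $\mathfrak e$. Divide $m$ by a balanced generator of $\mathfrak e\mathfrak c'$, where $\mathfrak c'$ is a fixed class representative. The quotient lies in $\mathfrak b\mathfrak c'^{-1}$ and has size $O(Y)$, where
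$$Y=M(\mathbf N\mathfrak e)^{-1/n}\gg U^{1/n}.$$

Split this quotient into residue classes modulo $q$, and into cubes whose side is $Y$ divided by a large power of $\mathcal L$. The phase is constant on each cube up to an acceptable error. The cubes meeting the boundary of the set defined by $\|m\|\le M$ and $\mathbf N\mathfrak d>U$ are negligible. Lemma 3.1 (1) applies to the other cubes. Since $\sum_{\mathfrak e}Y^n\ll M^n\mathcal L$, the claim follows.

It remains to make the coefficients bounded. Let $c,B$ be as in Theorem 5.2, and fix $p$ with $cp/2\ge B+9$. If $A_1$ is large, (3.2) gives
$$\sum_{\substack{0<\|m\|\le M\\\tau(m)>J^{c/2}}}\tau(m)\ll J^{-cp/2}M^n\mathcal L^{C_p}\ll J^{-B-8}M^n.$$
The part of the convolution coming from these $m$ is supported on $O(J^{-8}N^n)$ points. So it has $\|\cdot\|_2\ll J^{-2}\mathcal L^C$.

The function $\alpha=J^{-c/2}\alpha_0\mathbf 1_{\tau\le J^{c/2}}$ is bounded by $1$ and satisfies (5.1). By Theorem 5.2, the sum of our $O(\mathcal L)$ functions has seminorm $O(J^{-c/2}\mathcal L^C)$. Take $A_1$ large, and restrict to $\Omega$ by Lemma 4.1 (3). This proves Theorem 2.4. ∎

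## 7. Proofs of the main theorems

**Setting 7.1.** Consider a product of $r$ von Mangoldt functions; for Theorem B, replace $r$ by $r+1$ here. Put $Q=N^{1/(100r)}$. By Section 3.1, the functions $\Lambda$ and $\Lambda_{Q'}$, for $Q'\le Q$, have $2r$-th moments $O(\mathcal L^C)$ on $\|x\|\ll N$. We use this through Hölder's inequality without further comment.

### 7.1. The main terms

Let $\psi_i:\mathbb Z^d\to\mathfrak a_i$ be affine maps. For squarefree ideals $\mathfrak q_i$ of the respective fields, put
$$\sigma(\mathfrak q_1,\dots,\mathfrak q_r)=\mathbb E_x\prod_i\frac{\mu(\mathfrak q_i)}{\varphi(\mathfrak q_i)}c_{\mathfrak q_i}(\psi_i(x)),$$
where the average is over a full period.

**Lemma 7.2.** *Let $\Delta$ be an integer with $1\le|\Delta|\ll N^C$. Suppose that for every prime $p$ above a fixed bound, and all squarefree $\mathfrak q_i\mid p$ that are not all trivial,*
$$\sigma(\mathfrak q_1,\dots,\mathfrak q_r)\ll\begin{cases}p^{-2}&\text{if }p\nmid\Delta,\\p^{-1}&\text{if }p\mid\Delta.\end{cases}\tag{7.1}$$
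*Then $\mathfrak S(\psi)$ exists, and it is positive if every $\delta_p$ is. Moreover there is a fixed $c'>0$ such that, for every convex $\Omega\subset\mathbb R^d$ of diameter $O(N)$,*
$$\sum_{x\in\Omega\cap\mathbb Z^d}\prod_i\Lambda_Q(\psi_i(x))=\mathfrak S(\psi)\,\#(\Omega\cap\mathbb Z^d)+O(N^{d-c'}).$$

*Proof.* Expand the product. There are $O(Q^r)$ terms, each bounded and periodic with period at most $Q^r$. So the left side is
$$\#(\Omega\cap\mathbb Z^d)\prod_i\kappa_i^{-1}\sum_{\mathbf N\mathfrak q_i\le Q}\sigma(\mathfrak q_1,\dots,\mathfrak q_r)+O(Q^{2r}N^{d-1}).$$

By the Chinese remainder theorem, $\sigma$ factors over the rational primes. Put $\varepsilon=1/(2\sum_i[K_i:\mathbb Q])$. Then (7.1) gives
$$\sum|\sigma(\mathfrak q_1,\dots,\mathfrak q_r)|\prod_i(\mathbf N\mathfrak q_i)^\varepsilon\ll\prod_p\bigl(1+O(p^{-3/2})\bigr)\prod_{p\mid\Delta}\bigl(1+O(p^{-1/2})\bigr)=N^{o(1)}.$$
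We may therefore complete the series with error $Q^{-\varepsilon}N^{o(1)}$.

The completed series is an absolutely convergent Euler product. Its factor at $p$ is $\delta_p\prod_i\prod_{\mathfrak p\mid p}(1-1/\mathbf N\mathfrak p)^{-1}$, where $\mathfrak p$ runs over primes of $K_i$. For each field, Mertens' theorem gives
$$\prod_{p\le y}\Bigl((1-1/p)\prod_{\mathfrak p\mid p}(1-1/\mathbf N\mathfrak p)^{-1}\Bigr)\to\kappa_i.$$
This identifies the constant as $\mathfrak S(\psi)$. ∎

In each proof below, we first show that $\Lambda$ may be replaced by $\Lambda_Q$. We then verify (7.1).

### 7.2. Proof of Theorem A

Replace the factors one at a time. At the $i$-th step, the difference is $\sum_kc_kF(x_i+ks_i)$ with $F=(\Lambda-\Lambda_Q)\mathbf 1_{\Omega_i}$. The coefficients $c_k$, for $|k|\ll N$, do not depend on $x_i$. The average of $\sum|c_k|^2$ over the other $x_j$ is $O(N\mathcal L^C)$.

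By Lemma 4.1 (1) and Theorem 2.4, the difference has mean square $O(N^2\mathcal L^{-3A})$. Chebyshev's inequality gives the required bound for the exceptional set.

Let $\Delta$ be the discriminant of
$$g(t)=\prod_i\frac{N_{K_i/\mathbb Q}(x_i+ts_i)}{\mathbf N\mathfrak a_i}\in\mathbb Z[t].$$
It is a non-zero polynomial in the coordinates of the $x_i$, so it vanishes for a proportion $O(1/N)$ of the tuples. Suppose that $\Delta\ne0$.

Let $p$ be large, and let $\mathfrak d_i\mid p$ be squarefree ideals, not all trivial. The conditions $\psi_i(k)\in\mathfrak d_i\mathfrak a_i$ hold on at most one class of $k$ modulo $p$. Expanding the Ramanujan sums gives $\sigma\ll1/p$.

If $\prod\mathbf N\mathfrak d_i=p$, there is exactly one such class. If $\prod\mathbf N\mathfrak d_i\ge p^2$ and a class exists, then $p^2\mid g(k)$ on the whole class, and so $p\mid\Delta$. Thus for $p\nmid\Delta$, the mean of $\prod c_{\mathfrak q_i}(\psi_i(k))$ is $O(1)$, and it vanishes when $\prod\mathbf N\mathfrak q_i=p$. This proves (7.1). Now apply Lemma 7.2 with $d=1$. ∎

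### 7.3. Proof of Theorem B

Let $Q_1$ be a large power of $\mathcal L$. For $i=1,\dots,r$ in turn, replace the $i$-th factor by $\Lambda_{Q_1}\mathbf 1_{\Omega_i}$. To bound the change, fix all $k_j$ with $j\ne i$. Apply Lemma 4.1 (2) with $P=h_i+P_i$, and with $G$ the product of the other factors. By Theorem 2.4, the change has mean square $O(N^{2n}\mathcal L^{-3A})$.

The product of these $r$ models is a combination of additive characters of total weight $O(Q_1^r)$. For $F$ supported on a region, we have
$$|\widehat F(\xi)|\ll N^n\|F\|_*.$$
This follows from Lemma 4.1 (1), with $c_k=N^{-1}e(-k\operatorname{Tr}s\xi)$ for $1\le k\le N$, and the Cauchy–Schwarz inequality. Apply it on the region $\bigcap_i(\Omega_i-t_i)$. We may then replace the remaining $\Lambda$ by $\Lambda_{Q_0}$, where $Q_0$ is a much larger power of $\mathcal L$.

The same replacements work if we start from $\Lambda_Q$ instead of $\Lambda$. So the two sums agree to within $O(N^n\mathcal L^{-A})$, outside a proportion $O(\mathcal L^{-A})$ of the tuples.

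After discarding a negligible set, we may assume that the $t_i$ are distinct. Put $\Delta=\prod_{i<j}N_{K/\mathbb Q}(t_i-t_j)$. Here $\sigma$ factors over prime ideals $\mathfrak p$. The function $c_{\mathfrak p}(x+t_i)/\varphi(\mathfrak p)$ equals $1$ on one class modulo $\mathfrak p$, and $-1/\varphi(\mathfrak p)$ elsewhere.

A single such function has mean zero. A product of several has mean $O(1/\mathbf N\mathfrak p)$, which improves to $O(1/(\mathbf N\mathfrak p)^2)$ if the $t_i$ are distinct modulo $\mathfrak p$. This proves (7.1), and Lemma 7.2 applies. ∎

### 7.4. Proof of Theorem C

We replace the $i$-th factor by $\Lambda_{Q_i}$, in the order $i=r,r-1,\dots,1$. Each $Q_i$ is a power of $\mathcal L$, chosen much larger than $Q_{i+1},\dots,Q_r$.

At step $i$, expand the factors already replaced into additive characters, of total weight $O(Q_{i+1}\cdots Q_r)$. It then suffices to save an arbitrary power of $\mathcal L$ in
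$$\sum_{x\in\Omega\cap\mathbb Z^d}G(x)F(\psi_i(x))e(\xi\cdot x).\tag{7.2}$$
Here $F$ is $\Lambda-\Lambda_{Q_i}$, cut off to a sufficiently large ball of radius $O(N)$. The function $G$ is the product of the factors with index $j<i$, so it is invariant under translation by $u_i$.

Replace $x$ by $x+ku_i$ in the summand, and average over $1\le k\le\varepsilon N$. Each shift changes the domain by $O(\varepsilon N^d)$ points, at a cost of $O(\varepsilon^{1/2}N^d\mathcal L^C)$.

On our box, $\psi_i$ is at most $O(N^{d-[K_i:\mathbb Q]})$-to-one. Apply the Cauchy–Schwarz inequality, and then Lemma 4.1 (1) with $s=\dot\psi_i(u_i)$. This bounds (7.2) by
$$O\bigl(N^d\mathcal L^C(\varepsilon^{1/2}+\varepsilon^{-1/2}\|F\|_*)\bigr).$$
Taking $\varepsilon$ to be a large negative power of $\mathcal L$ and using Theorem 2.4, we obtain the required saving. The same procedure applies if we start from $\Lambda_Q$. So we may replace every $\Lambda$ by $\Lambda_Q$.

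It remains to verify (7.1) with $\Delta=1$. Let $p$ be large, and let $i$ be the largest index for which $\mathfrak q_i$ is non-trivial. Expand the Ramanujan sums into additive characters $\chi_j$. A term survives the average only if
$$\prod_{j\le i}\chi_j\circ\dot\psi_j=1.$$
Since $\dot\psi_i$ is surjective modulo $p$, the other characters determine $\chi_i$. Hence $|\sigma|\le1/\varphi(\mathfrak q_i)$.

Evaluating the relation at $u_i$ gives $\chi_i(\dot\psi_i(u_i))=1$. This is impossible if $\mathbf N\mathfrak q_i=p$, because $\dot\psi_i(u_i)$ then generates the group $\mathfrak a_i/\mathfrak q_i\mathfrak a_i$. So either $\sigma=0$ or $\mathbf N\mathfrak q_i\ge p^2$. This proves (7.1), and Lemma 7.2 completes the proof. ∎
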